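\documentclass[10pt,a4paper]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{cite}
\usepackage{url}
\usepackage[toc,page]{appendix}

\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}

\title{Negatively curved manifolds without polyhedral models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Spaces of non-positive curvature are often built by gluing Euclidean or hyperbolic simplices along their faces. To understand which smooth spaces can be modelled in this way, we study harmonic maps into such complexes. We show that the loci where simplices are glued contribute nothing to the Bochner formulas of a harmonic map. This holds for every $CAT(0)$ complex with finitely many shapes of simplices, in any dimension, however the simplices meet. We deduce that a cocompact lattice of an irreducible symmetric space of noncompact type, other than a real or complex hyperbolic space, fixes a point whenever it acts on such a complex by simplicial isometries. In particular, closed quaternionic hyperbolic manifolds of dimension at least $8$ are negatively curved, but are not homotopy equivalent to any non-positively curved piecewise Euclidean or piecewise hyperbolic complex. This gives a negative answer to the question of whether negatively curved manifolds have polyhedral models.
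\end{abstract}

{\bf Keywords:} $CAT(0)$ space, Polyhedral complex, Quotient metric, Harmonic map, Lattice, Fixed point

\section{Introduction}

Singular spaces of non-positive curvature appear throughout geometry and its applications, as buildings, as cube complexes, and as spaces of phylogenetic trees~\cite{bh,bhv}. These examples share one construction. Simple pieces $\tau$ are glued along faces, and distance is measured by the quotient metric
\begin{equation} \label{quotient}
d(p,q)=\inf\Big\{\sum_{i=1}^k d_{\tau_i}(p_{i-1},p_i)\ \Big|\ p_0=p,\ p_k=q,\ p_{i-1},p_i\in\tau_i\Big\}.
\end{equation}
Geometry is thereby reduced to finite data, so it is natural to ask how much of smooth geometry can be recovered. \emph{Does every closed Riemannian manifold of negative sectional curvature admit a non-positively curved metric of this kind?}

The question is discussed in~\cite{cdm,doz}. The answer is yes for constant curvature, and no if one only assumes non-positive curvature. To our knowledge, the case of negative curvature has remained open. The known counterexamples owe their rigidity to flats, and a negatively curved manifold has none.

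The gluing construction resembles the one that Feragen et al.~\cite{feragen} use for statistics on tree-like shapes. They glue Euclidean spaces along the subspaces where tree edges collapse, impose the quotient Euclidean distance, and sort points by the glued subspaces on which they lie. All curvature is then confined to the gluing loci, and the $CAT(0)$ inequality, where it holds, makes Fr\'echet means well behaved. A harmonic map is a continuous counterpart of a Fr\'echet mean. We sort the points of its domain by the simplex to which they are sent, and ask how much curvature the map picks up at the gluing loci. \emph{It turns out to pick up none.}

This paper has two main contributions. The first is an exact Bochner identity for harmonic maps into arbitrary $CAT(0)$ complexes (theorem~\ref{identity}). The second is a fixed point theorem for cocompact lattices (theorem~\ref{fixed}), which answers the question above in the negative (corollary~\ref{nomodel}).

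In section~\ref{related} we review earlier work. Section~\ref{spaces} describes the complexes and states the fixed point theorem. The Bochner identity is proved in section~\ref{curvature}, and the fixed point theorem in section~\ref{rigidity}. Section~\ref{examples} contains examples.

\subsection{Related work} \label{related}

Charney, Davis and Moussong~\cite{cdm} construct non-positively curved piecewise Euclidean metrics on real hyperbolic manifolds. Leeb~\cite{leeb} and Davis, Okun and Zheng~\cite{doz} rule out such metrics on irreducible locally symmetric manifolds of higher rank. A recent preprint~\cite{openai} constructs a hyperbolic group with no geometric $CAT(0)$ action at all. Our examples are of a different nature, since they have smooth negatively curved models and lack only polyhedral ones.

For smooth targets, the rigidity of harmonic maps from locally symmetric spaces is due to Corlette~\cite{corlette}, Mok, Siu and Yeung~\cite{msy}, and Jost and Yau~\cite{jy}, building on Matsushima~\cite{matsushima}. Gromov and Schoen~\cite{gs} extended the method to Euclidean buildings and a class of complexes containing them. They show that the singular set of a harmonic map has codimension two, which allows integration by parts. Daskalopoulos and Mese~\cite{dm} carried this out for DM-complexes, with an application to hyperbolic buildings in~\cite{dmv}, and Breiner, Dees and Mese~\cite{bdm} treated general Euclidean buildings. In all these targets, adjacent cells lie in a common smooth submanifold. A general complex has no such property. For arbitrary $CAT(0)$ targets, a Bochner inequality for the energy density is available~\cite{freidin,zzz}, but it does not give the rigidity formulas.

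There are also fixed point theorems obtained by other methods. Groups with property (T) fix a point on finite-dimensional $CAT(0)$ cube complexes~\cite{nr}, although some act properly on Euclidean buildings. Farb~\cite{farb} introduced property $\mathrm{FA}_n$, the fixed point property for $n$-dimensional $CAT(0)$ complexes. Fr\k{a}czyk and Lowe~\cite{fl} proved it for cocompact lattices in $SL_m(\R)$ when $n\le\lfloor m/8\rfloor-1$. For the complexes considered here, we need no bound on the dimension.

Several of our tools are borrowed. Splitting a harmonic map into components along and transverse to a stratum goes back to~\cite{gs,dm}. Comparing a harmonic map with its translates, as in lemma~\ref{regularity}, is the method of Korevaar and Schoen~\cite{ks}. Capacity cutoffs and the divergence structure of Jacobians are classical. The new step is to combine these through the \emph{rank} of the transverse part of the pull-back metric. This avoids any structure theory for the singular set.

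\section{Spaces glued from simplices} \label{spaces}

\begin{defn}[Complex]
Fix $\kappa\in\{0,-1\}$. A \emph{complex} is a connected simplicial complex $X$ whose simplices are Euclidean ($\kappa=0$) or hyperbolic ($\kappa=-1$), belong to finitely many isometry classes, and are glued by isometries of faces. It carries the metric~\eqref{quotient}. We do not assume local finiteness.
\end{defn}

Cubical and other polyhedral complexes with finitely many shapes are included, by barycentric subdivision. A complex is a complete geodesic space. Moreover, every $p\in X$ has a neighborhood in which each point $q$ shares a simplex with $p$, and $d(p,q)$ is the distance in that simplex \cite[chapter I.7]{bh}.

\begin{thm} \label{fixed}
Let $M$ be an irreducible symmetric space of noncompact type which is not a real or complex hyperbolic space, and let $\Gamma$ be a discrete cocompact group of isometries of $M$. Every action of $\Gamma$ by simplicial isometries on a $CAT(0)$ complex has a global fixed point.
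\end{thm}

We prove this in section~\ref{fixedproof}.

\begin{cor} \label{nomodel}
Let $N$ be a closed quaternionic hyperbolic manifold of real dimension at least $8$. Every continuous map from $N$ to a locally $CAT(0)$ complex is null-homotopic. In particular, $N$ has sectional curvature in $[-4,-1]$, but is not homotopy equivalent to any such complex.
\end{cor}

\begin{proof}
Let $N\to K$ be such a map. The universal cover of $K$ is a $CAT(0)$ complex, hence contractible, and $\pi_1(K)$ acts freely on it. By theorem~\ref{fixed}, the image of $\pi_1(N)$ fixes a point, so it is trivial. The map therefore lifts to the universal cover.
\end{proof}

Such manifolds exist in every dimension $4m\ge 8$~\cite{borel}.

\subsection{Coordinates along a simplex}

We place each simplex $\tau$ in a flat space $E_\tau$. For $\kappa=0$ this is its affine span. For $\kappa=-1$ it is the Minkowski space spanned by $\tau$ in the hyperboloid model $\{\ip{q}{q}=-1\}$. If $\tau\subset\tau'$, then $E_\tau\subset E_{\tau'}$, and the orthogonal complement is positive definite in both cases.

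The \emph{carrier} of a point is the simplex containing it in its interior. The open star $\st(\tau)$ consists of the points whose carrier contains $\tau$. For $q\in\st(\tau)$ with carrier $\tau'$, let $V_\tau(q)\in E_\tau$ be the orthogonal projection of $q\in E_{\tau'}$, and set
\[
\rho_\tau(q)=|q-V_\tau(q)|.
\]
These definitions are compatible with passing to faces, so $V_\tau$ and $\rho_\tau$ are locally Lipschitz on $\st(\tau)$. The function $\rho_\tau$ vanishes exactly on the interior of $\tau$. Near a point $p$ of that interior,
\begin{equation} \label{rho}
\rho_\tau^2=
\begin{cases}
d(p,\cdot)^2-|V_\tau-p|^2 & \text{if }\kappa=0,\\
-1-\ip{V_\tau}{V_\tau} & \text{if }\kappa=-1.
\end{cases}
\end{equation}

\subsection{From almost fixed points to fixed points}

The following observation is standard.

\begin{lem} \label{almost}
For each complex $X$ there is an $\epsilon>0$ with the following property. If a group acts by simplicial isometries, and some point is moved less than $\epsilon$ by every element of a generating set, then the group fixes a point.
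\end{lem}

\begin{proof}
The barycentric coordinates on $X$ are Lipschitz with a common constant $L$. Let $\delta=(\dim X+1)^{-2}$ and $\epsilon=\delta/(2L)$. Sorting the coordinates of the given point $q$, we find a nonempty set $A$ of vertices of its carrier whose coordinates exceed all the others by at least $\delta$. Let $\gamma$ be a generator. The $|A|$ largest coordinates of $\gamma q$ belong to $A$, because $d(q,\gamma q)<\epsilon$. They also belong to $\gamma A$. Thus $\gamma A=A$, and the barycenter of $A$ is fixed.
\end{proof}

\section{Curvature seen by a harmonic map} \label{curvature}

In this section, $M$ is a homogeneous Riemannian manifold of dimension $n\ge3$, the set $\Omega\subset M$ is open, and $X$ is a $CAT(0)$ complex. Indices refer to an orthonormal frame, and repeated indices are summed. Our curvature convention is
\[
(\nabla_i\nabla_j-\nabla_j\nabla_i)\alpha_k=R_{ijkm}\alpha_m,\qquad \Ric_{jm}=R_{ijim}.
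\]
Derivatives are understood weakly. The letter $C$ denotes constants which are uniform on compact sets.

\subsection{Harmonic maps into metric spaces}

We use the following facts from the theory of Korevaar and Schoen \cite[sections 1.9, 1.12 and 2.2--2.6]{ks}, valid for all complete $CAT(0)$ targets.

\begin{itemize}
\item[(H1)] A map $u$ of finite energy has a \emph{pull-back tensor} $\pi=\pi(u)$, an integrable field of nonnegative symmetric forms, and its energy is $\int\tr\pi$. If $Z$ is a smooth vector field with flow $\phi_t$, then $d(u,u\circ\phi_t)/|t|\to\pi(Z,Z)^{1/2}$ in $L^2_\loc$, and also almost everywhere if $u$ is Lipschitz. Along almost every flow line, $u$ is absolutely continuous with this speed.
\item[(H2)] On a small ball, $u$ can be replaced by an energy minimizer with the same boundary values, and the resulting map has finite energy. Locally minimizing maps are called \emph{harmonic}. They are locally Lipschitz.
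\item[(H3)] If $u$ and $u'$ are harmonic, then $d(u,u')^2$ is weakly subharmonic. Moreover, $\Delta\, d(u,p)^2\ge2\tr\pi(u)$ for every $p\in X$.
\end{itemize}

The last inequality is the first variation of energy when $u$ is moved towards $p$ along geodesics; see also \cite[proposition 2.2]{gs}.

\begin{lem} \label{regularity}
Let $u\colon\Omega\to X$ be harmonic.
\begin{itemize}
\item[i)] We have $\pi\in L^\infty_\loc\cap W^{1,2}_\loc$, and $\Delta\tr\pi$ is a signed Radon measure.
\item[ii)] Every $x\in\Omega$ is a Lebesgue point of $\pi$. Let $\pi(x)$ be the Lebesgue value. For each $\epsilon>0$, we have $\pi\le\pi(x)+\epsilon g$ almost everywhere near $x$, where $g$ is the metric and forms are compared in a chart.
\end{itemize}
\end{lem}

\begin{proof}
Let $Z$ be a Killing field. Then $u\circ\phi_t$ is harmonic, so the functions $d(u,u\circ\phi_t)^2/t^2$ are subharmonic by (H3). They are locally uniformly bounded by (H2), hence bounded in $W^{1,2}_\loc$ by the Caccioppoli inequality. Their limit $w=\pi(Z,Z)$ is therefore a locally bounded subharmonic function in $W^{1,2}_\loc$, and $\Delta w$ is a Radon measure. Near each point there is a frame of Killing fields. By polarization, the components of $\pi$ are combinations of such functions $w$ with smooth coefficients. This proves i).

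Let $m(r)$ be the essential supremum of $w$ on $B(x,r)$. By the weak Harnack inequality \cite[theorem 8.18]{gt}, the mean of $m(4r)-w$ over $B(x,2r)$ is at most $C(m(4r)-m(r))$, which tends to $0$. Hence $x$ is a Lebesgue point of $w$, and the Lebesgue value is $\lim_{r\to0}m(r)$. Polarization gives the first claim in ii). For the second, apply the formula for the Lebesgue value to a sufficiently fine finite net of Killing fields, and use that $\pi$ is bounded.
\end{proof}

\subsection{Second derivatives}

Fix a harmonic map $u\colon\Omega\to X$. For each simplex $\tau$, let
\[
\Omega_\tau=u^{-1}(\st(\tau)),\qquad S_\tau=\{x\in\Omega\mid u(x)\text{ has carrier }\tau\}.
\]
The set $\Omega_\tau$ is open, and $S_\tau$ is closed in it. Only countably many $S_\tau$ are nonempty, since those belonging to simplices of a given dimension are relatively open in their union. From now on we write $V_\tau$ for $V_\tau\circ u$.

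We claim that
\begin{equation} \label{pullback}
\pi_{ij}=\ip{\nabla_iV_\tau}{\nabla_jV_\tau}\quad\text{almost everywhere on }S_\tau.
\end{equation}
Indeed, let $x$ be a density point of $S_\tau$ at which $V_\tau$ is differentiable. Each $y$ near $x$ lies within $o(|y-x|)$ of a point $y'\in S_\tau$, and $d(u(x),u(y'))$ is the distance in $\tau$. Now use (H1). The argument applies to any locally Lipschitz map.

\begin{lem} \label{equation}
On $\Omega_\tau$ we have $\Delta V_\tau=|\kappa|(\tr\pi)V_\tau$. In particular, $V_\tau\in C^1\cap W^{2,2}_\loc$.
\end{lem}

\begin{proof}
If $\tau\subset\tau'$, then $V_\tau$ is a projection of $V_{\tau'}$, so it suffices to work near a point $x\in S_\tau$. Let $\xi$ be a vector in $E_\tau$ and let $\eta$ be a smooth function supported near $x$. Define $u_t(y)$ by adding $t\eta(y)\xi$ to $u(y)$ in the flat space of its carrier, and, if $\kappa=-1$, rescaling onto the hyperboloid. This changes only the coefficients of the vertices of $\tau$, which are bounded away from zero, so carriers are preserved for small $t$. The operation is compatible with passing to faces and uniformly Lipschitz on simplices. Thus $u_t$ is Lipschitz.

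We compute $\pi(u_t)$ on each $S_{\tau'}$ using \eqref{pullback}. For $\kappa=-1$, the rescaling divides by the square root of $1-2t\eta\ip{\xi}{V_\tau}+O(t^2)$. In both cases,
\[
\tr\pi(u_t)=\tr\pi+2t\ip{\xi}{\nabla_i\eta\,\nabla_iV_\tau+|\kappa|\,\eta\,(\tr\pi)V_\tau}+O(t^2),
\]
uniformly almost everywhere. Minimality gives the equation. Its right-hand side is locally bounded, which gives the regularity.
\end{proof}

At almost every $x\in S_\tau$ we may now define
\[
u_i=\nabla_iV_\tau,\qquad u_{ij}=\nabla_i\nabla_jV_\tau.
\]
Two Sobolev functions which agree on a set have the same derivatives almost everywhere on it. Thus, by \eqref{pullback} and lemma~\ref{regularity},
\begin{equation} \label{jets}
\pi_{ij}=\ip{u_i}{u_j},\qquad\nabla_k\pi_{ij}=\ip{u_{ki}}{u_j}+\ip{u_i}{u_{kj}}
\end{equation}
almost everywhere in $\Omega$. When $\kappa=-1$, we can also differentiate $\ip{V_\tau}{V_\tau}=-1$ twice on $S_\tau$. Together with lemma~\ref{equation}, this gives, for both values of $\kappa$,
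\begin{equation} \label{tangential}
u_{ij}=h_{ij}+|\kappa|\,\pi_{ij}\,u,\qquad h_{ii}=0,
\end{equation}
where $h_{ij}$ and $u_i$ are tangent to $\tau$. In particular, they lie in a positive definite subspace, which is orthogonal to $u$ when $\kappa=-1$.

\subsection{The Bochner identity}

Call a tensor $Q_{ijkl}$ on $M$ \emph{admissible} if it is parallel, antisymmetric in $i,j$, and antisymmetric in $k,l$. For a symmetric tensor $\sigma$ and a vector-valued symmetric tensor $H$, set
\begin{align*}
Y_Q(\sigma)_i&=Q_{ijkl}\nabla_k\sigma_{jl},\\
D_Q(\sigma)&=\dv Y_Q(\sigma)-\tfrac12Q_{ijkl}R_{ijkm}\sigma_{lm},\\
Q^\circ(H)&=Q_{ijkl}\ip{H_{jk}}{H_{il}}.
\end{align*}
The basic example is $I_{ijkl}=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}$, for which
\[
D_I(\sigma)=\dv Y_I(\sigma)-\Ric_{ij}\sigma_{ij},\qquad I^\circ(H)=\ip{H_{ij}}{H_{ij}}-\ip{H_{ii}}{H_{jj}}.
\]

Let $V$ be a smooth map into a Euclidean or Minkowski space, and write $\pi(V)_{ij}=\ip{\nabla_iV}{\nabla_jV}$. By the antisymmetry in $k,l$, we have $Y_Q(\pi(V))_i=Q_{ijkl}\ip{\nabla_j\nabla_kV}{\nabla_lV}$. Taking the divergence and using the antisymmetry in $i,j$ gives the classical identity
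\begin{equation} \label{flat}
D_Q(\pi(V))=Q^\circ(\nabla^2V).
\end{equation}
By approximation, it holds for $V\in C^1\cap W^{2,2}_\loc$. The next theorem says that it survives gluing unchanged.

\begin{thm} \label{identity}
Let $u\colon\Omega\to X$ be harmonic. For every admissible $Q$, the function $Q^\circ(u_{ij})$ is locally integrable, and
\[
D_Q(\pi)=Q^\circ(u_{ij})
\]
as distributions on $\Omega$.
\end{thm}

\subsection{Removable sets}

The proof of theorem~\ref{identity} removes the sets $S_\tau$ one dimension at a time, using the following lemma. Capacity means $W^{1,2}$-capacity, and $\lambda_1\ge\lambda_2\ge\cdots$ denote the eigenvalues of $\sigma$.

\begin{lem} \label{removable}
Let $U\subset M$ be open and $S$ closed in $U$. Let $\sigma\in L^\infty_\loc\cap W^{1,2}_\loc(U)$ be a symmetric tensor which vanishes almost everywhere on $S$. Assume the following.
\begin{itemize}
\item[a)] At almost every point there are vectors $A_i$ and $H_{ij}=H_{ji}$, in a Euclidean space of bounded dimension, with
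\[
\sigma_{ij}=\ip{A_i}{A_j},\qquad\nabla_k\sigma_{ij}=\ip{H_{ki}}{A_j}+\ip{A_i}{H_{kj}},
\]
and $|H|\in L^2_\loc(U)$.
\item[b)] For every $\epsilon>0$ there is an open set $O$ such that $\lambda_2<\epsilon$ almost everywhere on $O$, and $S\setminus O$ has capacity zero.
\end{itemize}
Let $Q$ be admissible, and let $F\in L^1_\loc(U)$ vanish almost everywhere on $S$. If $\dv Y_Q(\sigma)=F$ on $U\setminus S$, then the same holds on $U$.
\end{lem}

\begin{proof}
We write $Y=Y_Q(\sigma)$ as a field with integrable divergence plus a field which is small where $\sigma$ is close to rank one.

\medskip\noindent\emph{Step 1: The first field.} Let $\zeta=\sigma/\sqrt{\tr\sigma}$, with $\zeta=0$ where $\sigma=0$. We have $\tr\sigma=|A|^2$ and $|\nabla\sigma|\le2|A||H|$. So the approximations $\sigma/\sqrt{\tr\sigma+\delta}$ have gradient at most $3|H|$, and letting $\delta\to0$ shows that $\zeta\in W^{1,2}_\loc(U)$. Define
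\[
Y'_i=Q_{ijkl}\,\zeta_{lm}\nabla_j\zeta_{km}.
\]
For smooth $\zeta$, the antisymmetry in $i,j$ gives
\[
\dv Y'=Q_{ijkl}\nabla_i\zeta_{lm}\nabla_j\zeta_{km}+\tfrac12Q_{ijkl}\,\zeta_{lm}(\nabla_i\nabla_j-\nabla_j\nabla_i)\zeta_{km}.
\]
The commutator is an algebraic expression in $\zeta$, so the formula extends to $W^{1,2}_\loc$ by approximation. Thus $\dv Y'=G$ on all of $U$, where $G\in L^1_\loc(U)$ vanishes almost everywhere on $\{\zeta=0\}$, and hence on $S$.

\medskip\noindent\emph{Step 2: The remainder.} Let $Y''=Y-Y'$ and
\[
s=\frac{|\Lambda^2A|}{|A|}=\Big(\frac{\sum_{i<j}\lambda_i\lambda_j}{\sum_i\lambda_i}\Big)^{1/2},
\]
with $s=0$ where $A=0$. Then $\lambda_2/n\le s^2\le n^2\lambda_2$. We claim that
\begin{equation} \label{remainder}
|Y''|\le Cs|H|.
\end{equation}
Where $A=0$, both fields vanish. Elsewhere, the chain rule expresses $Y''$ as a function of $(A,H)$ which is linear in $H$, and smooth and homogeneous of degree one in $A$. It is therefore Lipschitz in $A$ with constant $C|H|$. The distance from $A$ to the matrices of rank one is $(\lambda_2+\dots+\lambda_n)^{1/2}\le Cs$. So it suffices to show that this function vanishes when $A$ has rank one.

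Write $A_i=\theta_iw$ with $|w|=1$, and let $\beta_{ij}=\ip{H_{ij}}{w}$ and $\nu=\theta/|\theta|$. On the one hand,
\[
Y_i=Q_{ijkl}\ip{H_{jk}}{A_l}=Q_{ijkl}\beta_{jk}\theta_l.
\]
On the other hand, $\nabla_j\sigma$ is the derivative of $\theta\otimes\theta$ as $\theta$ moves with velocity $\beta_{j\cdot}$. Since $\zeta=\theta\otimes\nu$, the chain rule gives $\nabla_j\zeta_{km}=\beta_{jk}\nu_m+\theta_k\dot\nu_m$ with $\dot\nu\perp\nu$. Hence $\zeta_{lm}\nabla_j\zeta_{km}=\beta_{jk}\theta_l$, so $Y'=Y$. This proves \eqref{remainder}.

\medskip\noindent\emph{Step 3: Cutting off.} Let $\chi\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[4,\infty)$. Put $\eta_\epsilon=\chi(s^2/\epsilon^2)$. This is a smooth function of $\sigma$, because it vanishes for $\sigma$ near $0$. Thus $\eta_\epsilon\in W^{1,2}_\loc$. Since $s$ is a Lipschitz function of $A$, we have $|\nabla\eta_\epsilon|\le C|H|/\epsilon$, and this gradient vanishes unless $\epsilon\le s\le2\epsilon$. By \eqref{remainder} and dominated convergence,
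\begin{equation} \label{flux}
|Y''|\,|\nabla\eta_\epsilon|\le C|H|^2\,\mathbf 1_{\{0<s\le2\epsilon\}}\longrightarrow0\quad\text{in }L^1_\loc(U).
\end{equation}

Fix $\varphi\in C^\infty_c(U)$. By b), the function $\eta_\epsilon$ vanishes almost everywhere on an open set $O$ for which the compact set $K=(S\cap\supp\varphi)\setminus O$ has capacity zero. Choose smooth functions $0\le\psi_j\le1$ which equal $1$ near $K$ and tend to $0$ both in $W^{1,2}$ and almost everywhere. Then $\varphi\eta_\epsilon(1-\psi_j)$ is a bounded $W^{1,2}$ function with compact support in $U\setminus S$. As $Y''\in L^2_\loc$ and $F-G\in L^1_\loc$, it is a valid test function for the equation $\dv Y''=F-G$ there. Let $j\to\infty$ and then $\epsilon\to0$. Using \eqref{flux}, and that $Y''=0$ where $s=0$, we obtain
\[
\dv Y''=(F-G)\,\mathbf 1_{\{s>0\}}\quad\text{on }U.
\]
Comparing this with the known equation on $U\setminus S$ shows that $F=G$ almost everywhere on $\{s=0\}\setminus S$. On $S$, both functions vanish almost everywhere. Hence $\dv Y''=F-G$ on $U$, and $\dv Y=F$.
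\end{proof}

\subsection{Proof of theorem~\ref{identity}}

We prove the theorem, for all admissible $Q$ at once, on the open set where the carrier of $u$ has dimension at least $k$. We use downward induction on $k$, starting with the empty set for $k>\dim X$. The statement is local, so it suffices to fix a $k$-simplex $\tau$ and prove it on $U=\Omega_\tau$. Write $S=S_\tau$ and $V=V_\tau$. By induction, the theorem holds on $U\setminus S$.

\subsubsection{The transverse tensor}

Define
\[
\sigma=\pi-\pi(V)\in L^\infty_\loc\cap W^{1,2}_\loc(U).
\]
On $S_{\tau'}$, for $\tau'\supset\tau$, let $W=V_{\tau'}-V$, and set $A_i=\nabla_iW$ and $H_{ij}=\nabla_i\nabla_jW$. These vectors lie in the positive definite complement of $E_\tau$ in $E_{\tau'}$. By \eqref{jets} and orthogonality, the two formulas in lemma~\ref{removable}~a) hold, and
\[
Q^\circ(u_{ij})=Q^\circ(\nabla^2V)+Q^\circ(H).
\]
On $S$ we have $A=0$ and $H=0$, so $\sigma=0$ almost everywhere there. Subtracting \eqref{flat} from the induction hypothesis gives
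\begin{equation} \label{transverse}
D_Q(\sigma)=Q^\circ(H)\quad\text{on }U\setminus S.
\end{equation}
It remains to extend \eqref{transverse} to $U$. This follows from lemma~\ref{removable}, with
\[
F=Q^\circ(H)+\tfrac12Q_{ijkl}R_{ijkm}\sigma_{lm},
\]
once we have checked that $|H|\in L^2_\loc(U)$ and that hypothesis b) holds.

\subsubsection{Square integrability}

By \eqref{tangential}, we have $\ip{u_{jj}}{u_i}=0$. Hence \eqref{jets} gives
\[
Y_I(\pi)_i=\nabla_i\pi_{jj}-\nabla_j\pi_{ji}=\tfrac12\nabla_i\tr\pi.
\]
So $D_I(\pi)$ is a signed Radon measure on $U$, by lemma~\ref{regularity}~i). By \eqref{flat}, the same is true of $D_I(\sigma)$. On $U\setminus S$, this measure has density $|H|^2-|H_{ii}|^2$ by \eqref{transverse}. The vector $H_{ii}=|\kappa|(\tr\pi)W$ is locally bounded on $U$, and $H=0$ on $S$. Therefore $|H|\in L^2_\loc(U)$.

\subsubsection{Points of rank at least two}

Since $\pi(V)$ is continuous, lemma~\ref{regularity}~ii) also holds for $\sigma$. In particular, $\sigma(x)$ is defined at every point, and $\lambda_2$ is upper semicontinuous. So we can take $O=\{\lambda_2<\epsilon\}$ in hypothesis b), provided that
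\[
S'=\{x\in S\mid\operatorname{rank}\sigma(x)\ge2\}
\]
has capacity zero.

Let $\rho=\rho_\tau\circ u$, so that $S=\{\rho=0\}$. Fix $x\in S$ and normal coordinates $z$ centered at $x$. We claim that
\begin{equation} \label{expansion}
\rho(z)^2=\sigma(x)(z,z)+o(|z|^2).
\end{equation}
On $S_{\tau'}$ we have $\rho=|W|$, so $d\rho\otimes d\rho\le\sigma$ almost everywhere. Together with lemma~\ref{regularity}~ii), this proves the inequality $\le$ in \eqref{expansion}.

For the converse, we first note that
\begin{equation} \label{laplace}
\Delta\rho^2\ge2\tr\sigma\quad\text{near }x.
\end{equation}
If $\kappa=0$, this follows from \eqref{rho} with $p=u(x)$, from (H3), and from $\Delta V=0$. If $\kappa=-1$, then \eqref{rho} and lemma~\ref{equation} give
\[
\Delta\rho^2=2(\tr\pi)(1+\rho^2)-2\tr\pi(V)=2\tr\sigma+2(\tr\pi)\rho^2.
\]
Now consider the functions $\rho(rz)^2/r^2$ on the unit ball. They are uniformly Lipschitz. Let $f$ be any uniform limit along a sequence $r\to0$. Since $x$ is a Lebesgue point of $\sigma$, inequality \eqref{laplace} gives $\Delta f\ge2\tr\sigma(x)$ for the Euclidean Laplacian. Thus $f(z)-\sigma(x)(z,z)$ is subharmonic and non-positive, and it vanishes at $0$. By the maximum principle it vanishes identically. This proves \eqref{expansion}.

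Work in a fixed chart, and let $x\in S'$. By \eqref{expansion}, as $y\in S$ tends to $x$, the direction of $y-x$ approaches $\ker\sigma(x)$, which has dimension at most $n-2$. So there are an orthogonal projection $\Pi$ onto a rational $(n-2)$-plane and an integer $j$ such that
\[
|y-x|\le2|\Pi(y-x)|\quad\text{for all }y\in S\text{ with }|y-x|<1/j.
\]
The points $x\in S'$ which share the same $\Pi$ and $j$, and lie in a ball of diameter less than $1/j$, form a Lipschitz graph over a subset of that plane. Hence $S'$ is a countable union of sets of finite $(n-2)$-dimensional Hausdorff measure. Such sets have capacity zero \cite[section 4.7]{eg}. This verifies hypothesis b) and completes the proof of theorem~\ref{identity}. \qed

\section{Fixed points for lattices} \label{rigidity}

From now on, $M$ is as in theorem~\ref{fixed}. It is an Einstein manifold, with $\Ric=-\lambda g$ for some $\lambda>0$.

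\subsection{A local inequality}

The hypothesis on $M$ enters through one algebraic fact, which goes back to Matsushima~\cite{matsushima} and Kaneyuki and Nagano~\cite{kn}.

\begin{prop}[{\cite{msy}; see also \cite{jy,pansu}}] \label{tensor}
There is an admissible tensor $Q$ on $M$ such that $Q_{ijkl}R_{ijkl}=0$ and $Q^\circ$ is positive definite on traceless symmetric tensors.
\end{prop}

Appendix~\ref{quaternionic} verifies this directly for quaternionic hyperbolic spaces, the case needed for corollary~\ref{nomodel}.

\begin{prop} \label{local}
There are an admissible tensor $P$ and a number $\mu>0$ such that every harmonic map $u\colon\Omega\to X$ satisfies
\[
\int\pi_{jl}\,P_{ijkl}\nabla_k\nabla_i\varphi\ \ge\ \mu\int\varphi\tr\pi
\]
for all nonnegative $\varphi\in C_c^\infty(\Omega)$.
\end{prop}

\begin{proof}
Let $P=Q-tI$, where $t>0$ is so small that $P^\circ\ge0$ on traceless symmetric tensors. Since $M$ is irreducible, the symmetric part of the parallel tensor $Q_{ijkl}R_{ijkm}$ is a multiple of $g$. Its trace is zero, so it vanishes. Thus
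\[
\tfrac12P_{ijkl}R_{ijkm}\pi_{lm}=t\lambda\tr\pi.
\]
Choose a frame in which $\pi$ is diagonal, with eigenvalues $\pi_i\ge0$. By \eqref{tangential},
\[
P^\circ(u_{ij})=P^\circ(h)+|\kappa|\sum_{i\ne j}P_{ijij}\,\pi_i\pi_j.
\]
The first term is nonnegative because $h$ is traceless. So is the second, because $2P_{ijij}=P^\circ(e_i\otimes e_j+e_j\otimes e_i)\ge0$ for each fixed pair $i\ne j$. Theorem~\ref{identity} now gives $\dv Y_P(\pi)\ge t\lambda\tr\pi$. Test this against $\varphi$ and put $\mu=t\lambda$.
\end{proof}

\subsection{Proof of theorem~\ref{fixed}} \label{fixedproof}

If a subgroup of finite index fixes a point, then $\Gamma$ has a bounded orbit and fixes its circumcenter \cite[corollary II.2.8]{bh}. By Selberg's lemma, we may therefore assume that $\Gamma$ is torsion-free and lies in the identity component of the isometry group. Then $N=M/\Gamma$ is a closed manifold, and the parallel tensor $P$ descends to it.

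Equivariant maps $u\colon M\to X$ of finite energy exist \cite[section 2.6]{ks}. For such a map, $\pi(u)$ descends to $N$. Let $\mathcal E(u)=\int_N\tr\pi(u)$, and let $\mathcal E_0$ be the infimum of $\mathcal E$. We show that $\mathcal E_0=0$. We do not need the infimum to be attained.

Cover $N$ by finitely many small balls $B_\alpha$, with a subordinate smooth partition of unity $\varphi_\alpha$. Fix an equivariant map $u$ and put $\delta=\mathcal E(u)-\mathcal E_0$. Let $u_\alpha$ be the equivariant map obtained by replacing $u$ with its harmonic extension on the lifts of $B_\alpha$. Then $\mathcal E(u_\alpha)\le\mathcal E(u)$.

Let $m$ be the pointwise midpoint of $u$ and $u_\alpha$. By convexity of the distance in $X$ and (H1), every smooth vector field $e$ satisfies
\[
\pi(m)(e,e)^{1/2}\le\tfrac12\big(\pi(u)(e,e)^{1/2}+\pi(u_\alpha)(e,e)^{1/2}\big).
\]
Square this, sum over an orthonormal frame $e_i$ on $B_\alpha$, and use $\mathcal E(m)\ge\mathcal E_0$. The result is
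\[
\sum_i\int_{B_\alpha}\big(\pi(u)(e_i,e_i)^{1/2}-\pi(u_\alpha)(e_i,e_i)^{1/2}\big)^2\le4\delta.
\]
We apply this to finitely many frames, chosen to include the fields $e_i$ and $(e_i+e_j)/\sqrt2$. By the Cauchy--Schwarz inequality and polarization,
\begin{equation} \label{close}
\int_{B_\alpha}|\pi(u)-\pi(u_\alpha)|\le C\sqrt{\delta\,\mathcal E(u)},
\end{equation}
with $C$ independent of $u$.

Apply proposition~\ref{local} to $u_\alpha$ and $\varphi_\alpha$, and use \eqref{close} to replace $\pi(u_\alpha)$ by $\pi(u)$. Summing over $\alpha$ gives
\[
\int_N\pi(u)_{jl}\,P_{ijkl}\nabla_k\nabla_i\Big(\sum_\alpha\varphi_\alpha\Big)\ \ge\ \mu\,\mathcal E(u)-C\sqrt{\delta\,\mathcal E(u)}.
\]
The left-hand side is zero, since $\sum_\alpha\varphi_\alpha=1$. Letting $\delta\to0$ yields $\mathcal E_0=0$.

Finally, fix a finite generating set of $\Gamma$ and a ball $B\subset M$. Each generator $\gamma$ is a product of finitely many time-one flows of Killing fields. These flows preserve volume, so integrating along their flow lines and using (H1) gives
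\[
\sum_\gamma\int_Bd(u(x),\gamma u(x))^2\,dx\le C\,\mathcal E(u).
\]
As $\mathcal E_0=0$, there are points of $X$ which all generators move arbitrarily little. By lemma~\ref{almost}, $\Gamma$ fixes a point. \qed

\section{Examples} \label{examples}

The first example shows what becomes of the curvature of the target. The second shows why lemma~\ref{removable} treats rank one separately. Both maps are defined on $\mathbb C\times\R$ and are independent of the last coordinate.

\begin{ex}[A cone point]
Let $X$ be a flat cone of total angle $2\pi\alpha$, with $\alpha=k/6>1$, tiled by equilateral triangles. In developing coordinates, $u=z^\alpha$ is a harmonic map onto $X$. We have $\tr\pi=2\alpha^2|z|^{2\alpha-2}$, and
\[
\tfrac12\Delta\tr\pi=u_{ij}\cdot u_{ij}=4\alpha^2(\alpha-1)^2|z|^{2\alpha-4},
\]
with no mass at the cone point. The integral over the unit disc is $2\alpha^2$ times the angle excess $2\pi(\alpha-1)$. The curvature of the cone has been absorbed into the Hessian of the map.
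\end{ex}

\begin{ex}[A branch point]
Let $X$ be a tripod. Send the three sectors on which $\operatorname{Re}z^{3/2}\ne0$ to the three legs, at distance $|\operatorname{Re}z^{3/2}|$ from the vertex. This map is harmonic. The preimage of the vertex has positive capacity, and $\pi$ is nonzero at almost every point of this hypersurface. A capacity argument cannot remove it. However, $\pi$ has rank at most one everywhere, so $Y''=0$, and step~1 in the proof of lemma~\ref{removable} gives the identity.
\end{ex}

\begin{ex}[The excluded spaces]
Real and complex hyperbolic spaces have cocompact lattices with infinite abelianization~\cite{millson,kazhdan}. These act on the line by integer translations, without a fixed point. Hence theorem~\ref{fixed} holds for exactly those irreducible symmetric spaces of noncompact type which it lists.
\end{ex}

\section{Discussion and conclusion}

We have studied harmonic maps into spaces glued from Euclidean or hyperbolic simplices, working inwards from the largest simplices to the smallest. Along each simplex the map satisfies a classical equation. Transverse to it, the points of rank at least two form a set of capacity zero, while near the remaining points the Bochner formula has the divergence structure of a Jacobian. As a result, the gluing leaves no trace in the formula (theorem~\ref{identity}).

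This extends the fixed point theorem for cocompact lattices from buildings to all $CAT(0)$ complexes (theorem~\ref{fixed}). It also shows that gluing simplices does not reproduce all of negative curvature, even up to homotopy (corollary~\ref{nomodel}).

Some questions are not addressed. We have assumed that the lattice is cocompact, and that the complex has finitely many shapes, all of the same constant curvature. We also do not decide whether closed complex hyperbolic manifolds have polyhedral models. Theorem~\ref{identity} applies to them, but proposition~\ref{tensor} does not.

\begin{appendices}

\section{The quaternionic tensor} \label{quaternionic}

We prove proposition~\ref{tensor} for the quaternionic hyperbolic space of real dimension $n\ge8$, with sectional curvature in $[-4,-1]$. Let $J$ range over a local triple of anticommuting orthogonal complex structures spanning the quaternionic structure. The curvature tensor is $R=-T$, where
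\[
T=I+\sum_JK^J,\qquad K^J_{ijkl}=J_{ik}J_{jl}-J_{il}J_{jk}+2J_{ij}J_{kl}.
\]
Contracting over all four indices gives, for $J\ne J'$,
\[
|I|^2=2n(n-1),\quad\ip{I}{K^J}=6n,\quad|K^J|^2=6n(n+1),\quad\ip{K^J}{K^{J'}}=-6n.
\]
Hence $\ip{I}{T}=2n(n+8)$ and $|T|^2=4n(5n+4)$. The tensor
\[
Q=I-cT,\qquad c=\frac{n+8}{2(5n+4)},
\]
is therefore admissible and orthogonal to $R$.

Let $h$ be traceless and symmetric. Then $I^\circ(h)=|h|^2$, and
\[
(K^J)^\circ(h)=3\tr(JhJh)=-3\ip{JhJ^{-1}}{h}.
\]
The three maps $h\mapsto JhJ^{-1}$ are commuting orthogonal involutions whose product is the identity. So their sum has eigenvalues in $\{3,-1\}$. It follows that $T^\circ(h)\le4|h|^2$, and
\[
Q^\circ(h)\ge(1-4c)|h|^2=\frac{3(n-4)}{5n+4}\,|h|^2.
\]
This is positive for $h\ne0$, as required.

\end{appendices}

\end{document}
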